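\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\ID{{\mathbb D}}
\def\oD{\overline{{\mathbb D}}}
\def\IK{{\mathbb K}}
\def\IR{{\mathbb R}}
\def\IC{{\mathbb C}}
\def\mA{{\cal A}}
\def\mB{{\cal B}}
\def\mC{{\cal C}}
\def\mS{{\cal S}}
\def\mE{{\mathsf E}}
\def\mF{{\mathsf F}}
\def\zbar{{\overline z}}
\def\wbar{{\overline w}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\title{Diffeomorphic minimisers of mean distortion:\\ a sharp log-log condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\footnotesize
Let $\mA$ be convex with $\mA'(1)>0$. We minimise $\int\mA(\IK(z,f))\,dz$ among homeomorphisms of finite distortion of the disk, or of a bounded convex domain onto the disk, with prescribed boundary values. We prove that there is a unique minimiser and that it is a diffeomorphism, for all boundary data of finite energy, if and only if
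\[ \int_1^\infty \frac{\mA'(t)\,\log^+\log^+\mA'(t)}{\mA(t)^2}\;dt<\infty. \]
This proves the conjecture of Astala, Iwaniec, Martin and Onninen for all $L^p$-means and all exponential means of distortion, and disproves it for certain smooth convex $\mA$. In particular, the hairs left open in the work of Martin and Yao do not occur.}
\end{abstract}

\section{Introduction}
Astala, Iwaniec, Martin and Onninen conjectured that mappings of least mean distortion are diffeomorphisms, \cite[Conjecture 13.1]{AIMO}, \cite[Conjecture 21.2.1]{AIM}. We follow the formulation of Martin and Yao \cite{MY4}, allowing any bounded convex domain $X\subset\IC$ in place of the unit disk $\ID$. Let $\mA:[1,\infty)\to[1,\infty)$ be convex and increasing. We write $\mA'$ for the right derivative, and throughout ``increasing'' means
\[ c_0:=\mA'(1)>0. \]
Put
\[ \mE(f)=\int_X\mA(\IK(z,f))\;dz,\qquad \IK(z,f)=\frac{|f_z|^2+|f_\zbar|^2}{|f_z|^2-|f_\zbar|^2}. \]
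A {\em barrier} is a sense-preserving homeomorphism $f_0:\overline X\to\oD$ which lies in $W^{1,1}_{loc}(X)$, has finite distortion, and satisfies $\mE(f_0)<\infty$. Let $\mF(f_0)$ be the class of barriers which agree with $f_0$ on $\partial X$.

\begin{conjecture}\label{conj}
For every barrier $f_0$ the energy $\mE$ has a unique minimiser in $\mF(f_0)$, and this minimiser is a diffeomorphism of $X$ onto $\ID$.
\end{conjecture}

For $\mA(t)=t$ the inverse of the minimiser is harmonic and the conjecture holds, \cite{AIMO,HKO}. In general one expects the inverse $h=f^{-1}$ of a minimiser to have a holomorphic {\em Ahlfors-Hopf differential}
\begin{equation}\label{AH}
\Phi=\mA'(\IK(w,h))\,h_w\overline{h_\wbar}.
\end{equation}
For integrands like $t^p$, Martin and Yao \cite{MY1,MY4} find a minimiser in an enlarged class which is a diffeomorphism onto a subdomain of $\ID$. The rest of $\ID$ consists of {\em hairs}, continua which $h$ collapses to boundary points, and they leave open whether hairs exist. For $\mA(t)=e^{pt}$ their regularity theorem assumes that (\ref{AH}) is holomorphic, \cite{MY3,MY4}. They have solved both problems between analytically finite Riemann surfaces \cite{MY3,MY5}, where there is no boundary and the differentials form a finite dimensional space. For smooth $\mA$ of linear growth, Guerra and Tione \cite{GT} show that orientation-preserving stationary points of the inverse problem are $C^1$, and smooth off a discrete set.

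\subsection{The log-log condition.}
The conjecture turns out to depend on the condition
\begin{equation}\label{L}
\int_1^\infty \frac{\mA'(t)\,\log^+\log^+\mA'(t)}{\mA(t)^2}\;dt<\infty.
\end{equation}
Let $t_j$ be the least $t$ with $\mA'(t)\geq\exp(e^j)$ and put $A_j=\mA(t_j)$, with $A_j=\infty$ if there is no such $t$. Since $1/A_j=\int_{t_j}^\infty\mA'/\mA^2$, condition (\ref{L}) is equivalent to
\begin{equation}\label{Lsum}
\sum_{j\geq1}1/A_j<\infty.
\end{equation}
It holds whenever $\mA'\leq\exp\exp(C\mA^{1-\epsilon})$. Thus it holds for $t^p$ with $p\geq1$, for $\exp(pt^\gamma)$ with $p>0$ and $\gamma\geq1$, for convex integrands equal to $\exp(t^\gamma)$ for large $t$ with $0<\gamma<1$, and for iterated exponentials. It also holds whenever $t\mA'(t)\leq c_1\mA(t)$, as is assumed in \cite{MY4}.

It can fail for smooth $\mA$. Raise $\mA'$ smoothly, on a very short interval to the left of each integer $k\geq2$, so that $\log\log\mA'(k)\geq\mA(k)$. Then the integral over $[k,\infty)$ is at least $1$ for every $k$.

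\subsection{Smoothness and uniqueness.}
\begin{theorem}\label{thm1}
Suppose (\ref{L}) holds and let $f_0$ be a barrier. Then $\mE$ has exactly one minimiser $f$ in $\mF(f_0)$. It is a diffeomorphism of $X$ onto $\ID$ with locally H\"older continuous derivatives. If $\mA\in C^\infty[1,\infty)$, then $f$ is $C^\infty$ and $h=f^{-1}$ has a holomorphic Ahlfors-Hopf differential.
\end{theorem}

\begin{theorem}\label{thm2}
Suppose (\ref{L}) fails. Then there are a barrier $f_0$ and a point of $X$ such that every $g\in\mF(f_0)$ has essentially unbounded distortion in every neighbourhood of that point. In particular $\mF(f_0)$ contains no diffeomorphism.
\end{theorem}

So Conjecture \ref{conj} holds for $\mA$ if and only if (\ref{L}) does. The proof of Theorem \ref{thm1} also shows that $h$ minimises the inverse energy among all $W^{1,2}$ mappings with nonnegative Jacobian and the same boundary values. Enlarging the class therefore does not lower the infimum. We do not treat weights, or integrands with $\mA'(1)=0$.

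\subsection{Method and notation.}
We approximate $\mA$ from below by integrands which are affine near $\infty$. Their minimisers are diffeomorphisms. We bound their differentials, first on the ``$f$-side'' and then on the ``$h$-side''. Finally we show that a hair of the limit can have no free end, and that a hair without free ends contradicts minimality.

Several ideas come from elsewhere. The role of (\ref{L}) is that of the Levinson-Sj\"oberg condition, and we use Domar's argument \cite{Do}. The Reich-Strebel inequality \cite{RS} was applied to uniqueness for these problems in \cite{IO,MY2}. We need a quantitative form, based on its interpretation as a Dirichlet principle for maps to trees (see \cite{MS}) and modelled on the convexity inequality of Korevaar and Schoen \cite{KS}. Collapse along vertical trajectories is studied for $\mA(t)=t$ in \cite{IO}. The use of approximating differentials to prove uniqueness, and of Runge approximation to build irregular extremals, goes back to \cite{BLMM} in the quasiconformal setting.

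We write $K\geq1$ for the linear distortion, so $\IK=\frac12(K+1/K)$, and put
\[ \mB(K)=\mA(\IK),\qquad \mB'(K)=\tfrac12\mA'(\IK)(1-K^{-2}). \]
The function $\mB$ is convex and $K\leq C\mB(K)$. We use the following fact from \cite{HK,HKO} without comment. If $g$ is a barrier, then $J(z,g)>0$ almost everywhere, $H=g^{-1}$ lies in $W^{1,2}(\ID)$ and has finite distortion, and the change of variables $z=H(w)$ is valid. We put $h_0=f_0^{-1}$.

If $\mF(f_0)$ contains a conformal map, Theorem \ref{thm1} is immediate from Weyl's lemma. In Sections 3--6 we assume that it does not, and that (\ref{L}) holds.

\section{The local equations}
In this section $\mA$ is smooth. A {\em regular solution} is a locally quasiconformal homeomorphism $h:\ID\to X$ for which (\ref{AH}) is holomorphic and not identically zero, and which is a smooth diffeomorphism off the zeros of $\Phi$. We put $f=h^{-1}$ and regard functions of $w$ also as functions of $z=h(w)$.

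Off the zeros we use a natural coordinate $\zeta=x+iy=\int\sqrt\Phi\,dw$. The words vertical and horizontal refer to it. Equation (\ref{AH}) becomes $\mA'(\IK)h_\zeta\overline{h_{\bar\zeta}}=1$, that is
\begin{equation}\label{frame}
h_x=ae^{i\theta},\quad h_y=ibe^{i\theta},\qquad a=Kb,\quad a^2-b^2=4/\mA'(\IK).
\end{equation}
Thus $a^{-2}=\frac12\mB'(K)$. The quantities $\lambda=-\log a$ and $\nu=-\log b=\lambda+\log K$ are functions of $K$, with $0<d\lambda<d\nu$. Since $a^2-b^2$ is nonincreasing in $K$,
\begin{equation}\label{c}
1\leq c:=\frac{a\,da}{b\,db}=K^2\frac{d\lambda}{d\nu}\leq K^2.
\end{equation}
The identity $h_{xy}=h_{yx}$ gives
\begin{equation}\label{compat}
b\,\theta_x=-a_y,\qquad a\,\theta_y=b_x.
\end{equation}
Differentiating (\ref{frame}) and substituting these, we find
\begin{equation}\label{nondiv}
h_{xx}+c\,h_{yy}=0.
\end{equation}
In the $z$-plane, $\partial_1=a^{-1}\partial_x$ and $\partial_2=b^{-1}\partial_y$ are the derivatives along the orthonormal vectors $e_1=e^{i\theta}$ and $e_2=ie^{i\theta}$. There (\ref{compat}) reads
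\begin{equation}\label{zside}
\partial_1\theta=\partial_2\lambda,\qquad \partial_2\theta=-\partial_1\nu.
\end{equation}

\begin{lemma}\label{qr}
A regular solution is a $C^1$ diffeomorphism, and $K$ satisfies the maximum principle. If $K\leq M$ on an open subset of $X$, then $\mu_f=f_\zbar/f_z$ has interior H\"older bounds there depending only on $M$, $c_0$ and $\mA'(M)$.
\end{lemma}
\noindent{\bf Proof.} Put $\Psi=\Phi/h_w^2=h_\zeta^{-2}=r^{-2}e^{-2i\theta}$, where $r=(a+b)/2$. By (\ref{compat}),
\[ \theta_y=\frac ra\frac{db}{dr}\,(\log r)_x,\qquad \theta_x=-\frac rb\frac{da}{dr}\,(\log r)_y. \]
Both coefficients lie in $[1/K,K]$, because $da/db=c/K$ does. So $\Psi$ has distortion at most $K$. Also $|\Psi|=|\mu_h|\mA'(\IK)$ is a strictly increasing function of $K$. Hence $\Psi$ is locally bounded, and extends across the zeros of $\Phi$ as a locally quasiregular map.

The image under $h$ of a small circle about a zero is a smooth Jordan curve, so its tangent has winding number one. Hence $h_w$ has winding number zero on this circle, and $\Psi$ has positive winding number. So $\Psi$ vanishes at each zero of $\Phi$. The maximum principle for $|\Psi|$ gives that for $K$.

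Finally $\mu_f=-\overline\Psi/\mA'(\IK)$ is a $(1/c_0)$-Lipschitz function of $\Psi$. Where $K\leq M$, the map $\Psi\circ f$ is $M^2$-quasiregular and bounded by $\mA'(M)$. This gives the H\"older bounds. A quasiconformal map with H\"older continuous Beltrami coefficient is a $C^{1,\alpha}$ diffeomorphism, \cite[Chapter 15]{AIM}. \hfill$\Box$

\begin{lemma}\label{cacc}
Let $\gamma$ be a locally Lipschitz function of $\nu$, vanishing for $K\leq2$ and with $\gamma'>0$ for $K>2$. Then for $\phi\in C_0^\infty(X)$,
\[ \int_{K>2}\phi^2\gamma'\,\big(|\partial_1\nu|^2+|\partial_2\lambda|^2\big)\,dz\leq4\int_{K>2}\frac{\gamma^2}{\gamma'}\,|\nabla\phi|^2\,dz. \]
\end{lemma}
\noindent{\bf Proof.} By (\ref{zside}), the field $(\partial_1\nu)e_1+(\partial_2\lambda)e_2$ is a rotation of $\nabla\theta$, and so is divergence free. Test it against $\phi^2\gamma$, and use $\partial_2\lambda\,\partial_2\nu\geq|\partial_2\lambda|^2$ and the Cauchy-Schwarz inequality. \hfill$\Box$

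\medskip

The next lemma says that $\lambda$ is comparable to a subharmonic function, up to an error whose size does not depend on $\mA$. Let $\mS$ be the Beurling transform, and put $\Lambda=(\lambda(K)-\lambda(2))^+$.

\begin{lemma}\label{theta}
There are a holomorphic function $\Theta$ on $X$, a function $\varepsilon$ with $|\varepsilon|\leq{\bf 1}_X$, and a function $m$ with $\Lambda-\frac12\leq m^+\leq2\Lambda$, such that
\[ \log|\Theta|=2m-\re\mS\varepsilon. \]
\end{lemma}
\noindent{\bf Proof.} Define
\[ \delta(K)=K\mB'(K)\int_K^\infty\frac{dt}{t^2\mB'(t)},\qquad m(K)=\int_2^K(1+\delta)\,d\lambda-\frac{\delta(K)}2. \]
As $\mB'$ is increasing, $0<\delta<1$, and the bounds on $m$ follow. Since $K\mB'=2e^{\lambda+\nu}$, we have $d\delta=(1+\delta)\,d\lambda-(1-\delta)\,d\nu$. Hence
\begin{equation}\label{dm}
d(m+\delta/2)=(1+\delta)\,d\lambda,\qquad d(m-\delta/2)=(1-\delta)\,d\nu.
\end{equation}
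Now $2\partial_\zbar=e^{i\theta}(\partial_1+i\partial_2)$ and $2\partial_z=e^{-i\theta}(\partial_1-i\partial_2)$. So (\ref{zside}) gives
\begin{align*}
2(m-i\theta)_\zbar&=e^{i\theta}\big[\partial_1(m-\nu)+i\,\partial_2(m-\lambda)\big],\\
(\delta e^{2i\theta})_z&=e^{i\theta}\big[\tfrac12\partial_1\delta-\delta\,\partial_1\nu+i\,(\delta\,\partial_2\lambda-\tfrac12\partial_2\delta)\big].
\end{align*}
These are equal by (\ref{dm}). With $\varepsilon=\delta e^{2i\theta}{\bf 1}_X$, the function $\Theta=\exp(2m-2i\theta-\mS\varepsilon)$ is therefore holomorphic off the zeros of $\Psi$.

Near such a zero $m\leq0$, and $\varepsilon=\delta\,\overline\Psi/|\Psi|$ with $\delta$ a H\"older function of $|\Psi|$ of size $O(|\Psi|\log(1/|\Psi|))$. So $\varepsilon$ is H\"older continuous, $\mS\varepsilon$ is bounded, and the singularity is removable. \hfill$\Box$

\section{The truncated problems}
We return to a general $\mA$, and extend $\mA'$ by $c_0$ to $t<1$. Fix a smooth probability density $\varphi$ supported in $[0,1]$. Define $\mA_n$, $n\geq2$, by
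\[ \mA_n(1)=\mA(1),\qquad \mA_n'(t)=\int_0^1\mA'\big(\min\{t-\epsilon_ns,\,n\}\big)\,\varphi(s)\,ds. \]
Here $\epsilon_n\leq1$ decreases to $0$ so fast that $\mA_n\geq\mA-1/n$ on $[1,n]$. Then $\mA_n$ is smooth, convex, and affine for $t\geq n+1$. Moreover $\mA_n\uparrow\mA$, and
\begin{equation}\label{trunc}
\mA'(\min\{t-1,n\})\leq\mA_n'(t)\leq\mA'(\min\{t,n\}).
\end{equation}
We write $\mE_n$ for the energy defined by $\mA_n$. For a $2\times2$ matrix $\xi$ put
\[ W_n(\xi)=\sup_{t\geq1}\Big\{\tfrac12\mA_n'(t)|\xi|^2+\big(\mA_n(t)-t\mA_n'(t)\big)\det\xi\Big\}. \]
If $\det\xi>0$, the supremum is attained at $t=\IK(\xi)$ and equals $\mA_n(\IK(\xi))\det\xi$. Otherwise it is attained for all $t\geq n+1$, and we set $\IK(\xi)=\infty$. Thus $\mE_n(g)=\int_\ID W_n(Dg^{-1})$ for $g\in\mF(f_0)$.

\subsection{Diffeomorphic minimisers.}
Smoothness off the zeros in the next lemma is in the spirit of \cite{GT}, who also use the $\sigma$-harmonic form of the equations. We give a direct proof.

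\begin{lemma}\label{base}
The integral $\int_\ID W_n(Dh)$ has a minimiser $h_n$ in $h_0+W_0^{1,2}(\ID)$. It is a homeomorphism $\oD\to\overline X$, and a regular solution for $\mA_n$ with differential $\Phi_n\in L^1(\ID)$.
\end{lemma}
\noindent{\bf Proof.} We drop the subscript and scale so that $\mA'(\infty)=1$. After adding a multiple of the null Lagrangian $\det\xi$, we have
\[ W(\xi)=\tfrac12\mA'(\IK)|\xi|^2+\beta(\IK)\det\xi,\qquad \beta(t)=\int_t^\infty s\mA''(s)\,ds\geq0. \]
This integrand is $C^1$, polyconvex and comparable to $|\xi|^2$. So a minimiser $h$ exists. Inner variation shows that $\Phi\in L^1(\ID)$ is holomorphic. Outer variation gives
\begin{equation}\label{outer}
{\rm div}\,\big(\mA'(\IK)\,Dh+\beta(\IK)\cof Dh\big)=0.
\end{equation}
So both components of $h$ solve ${\rm div}(\sigma\nabla\,\cdot)=0$, where
\[ \sigma=\mA'(\IK)\,I+\beta(\IK)\,J(w,h)\,(Dh^{T}Dh)^{-1}. \]
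The second term is absent for $\IK\geq n+1$, so $\sigma$ is symmetric, bounded and uniformly elliptic. In particular $h\in C(\oD)$.

Alessandrini and Nesi \cite{AN} prove that such a $\sigma$-harmonic map is a homeomorphism $\oD\to\overline X$ whenever its boundary values are a homeomorphism onto the convex curve $\partial X$. Hence $J(w,h)\geq0$. Also $\Phi\not\equiv0$, as $h$ is not conformal.

In a natural coordinate, (\ref{frame}) now holds almost everywhere with $b\geq0$, and $a$ is a smooth function of $b\in[0,\infty)$. By (\ref{outer}) there is locally a $W^{1,2}$ map $F$ with
\[ F_x=a_1e^{i\theta},\quad F_y=ib_1e^{i\theta},\qquad a_1=(1+\beta)a+\mA'b,\quad b_1=(1+\beta)b+\mA'a. \]
Using $d\beta=-\IK\,d\mA'$ and (\ref{frame}), one checks that $b\,da_1=b_1\,da$ and $a\,db_1=a_1\,db$. For $\IK\geq n+1$ we have $a_1=b_1=a+b$. So by (\ref{c}) both $a_1/b_1$ and $da_1/db_1=c\,b_1/a_1$ stay between positive constants.

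Since $F_\zeta=\frac12(a_1+b_1)e^{i\theta}$ and $F_{\bar\zeta}=\frac12(a_1-b_1)e^{i\theta}$, this means $F_{\bar\zeta}={\cal H}(F_\zeta)$, where ${\cal H}$ is smooth, vanishes near $0$, and has Lipschitz constant less than $1$. The difference quotients of $F$ are then uniformly quasiregular. So $F\in C^{1,\alpha}$, and $F$ is smooth by the Schauder estimates. As $Dh$ is a smooth function of $DF$, the map $h$ is smooth off the zeros of $\Phi$.

Where $\IK>n+1$, the function $F_\zeta=2h_\zeta$ is holomorphic with modulus $a+b\geq2$, and equality means $b=0$. By the minimum modulus principle, the set $\{b=0\}$ is open and closed in $\ID\setminus\Phi^{-1}(0)$. It is therefore empty, since $\int J(w,h)=|X|$.

Finally, $\log|\mu_h|=\log|\Phi/h_w^2|$ is harmonic where $\IK>n+1$. On a small punctured disk about a zero of $\Phi$, and for $k<1$ close to $1$, the function $\log^+(|\mu_h|/k)$ is therefore subharmonic, bounded, and zero on the outer circle. So it vanishes, and $h$ is locally quasiconformal. \hfill$\Box$

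\medskip

Put $f_n=h_n^{-1}$. Then
\begin{equation}\label{energy}
\mE_n(f_n)\leq\mE_n(f_0)\leq\mE(f_0),\qquad \int_\ID|Dh_n|^2=2\int_X\IK(z,f_n)\leq C.
\end{equation}
From now on, constants $C$ do not depend on $n$.

\subsection{A quantitative Reich-Strebel inequality.}
Let $\Phi\not\equiv0$ be holomorphic in $\ID$. Put $\omega=\re(\sqrt\Phi\,dw)$, which is defined up to sign. Let $d_\Phi(w,w')$ be the infimum of $\int|\omega|$ over paths from $w$ to $w'$. We use two standard consequences of Teichm\"uller's lemma in a simply connected domain, see \cite{St,Wo}.
\begin{itemize}
\item[(T1)] A vertical path, continued as far as possible in both directions without backtracking (it may turn at zeros), is a simple curve which leaves every compact set at both ends.
\item[(T2)] The metric quotient $T$ of $(\ID,d_\Phi)$ is an $\IR$-tree, into which every horizontal arc embeds isometrically.
\end{itemize}
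For $o\in T$ let $\rho_o(w)$ be the distance from $o$ to the image of $w$. By (T2), in a natural square $\rho_o$ has the form ${\rm const}+|x-x_0|$. So $\rho_o$ is subharmonic, and $d\rho_o=\pm\omega$ almost everywhere.

\begin{lemma}\label{RS}
Let $g\in\mF(f_0)$, $\chi=f_n\circ g^{-1}$ and $u(w)=d_{\Phi_n}(w,\chi(w))$. Then $u\in W_0^{1,2}(\ID)$ and
\[ 2\int_\ID|\nabla u|^2\,dw+c_0\int_X\frac{\IK(f_n(z),g\circ h_n)-1}{K(z,f_n)}\,dz\leq\mE_n(g)-\mE_n(f_n). \]
\end{lemma}
\noindent{\bf Proof.} Drop the subscript, and put $s_i=|Dg\,e_i|^2/J(z,g)$ for $i=1,2$. The form $f^*\omega$ is dual to $\pm e_1/a$. So a change of variables gives
\begin{equation}\label{mass}
\int_\ID|\omega|^2=\tfrac12\int_X\mB'(K)\,K\,dz,\qquad \int_\ID|\chi^*\omega|^2=\tfrac12\int_X\mB'(K)\,s_2\,dz.
\end{equation}
Both are finite, as $\mB'$ is bounded. We have $\IK_g=\frac12(s_1+s_2)$ and $\IK_{g\circ h}=\frac12(Ks_1+s_2/K)$. By convexity,
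\[ \mA(\IK_g)-\mA(\IK)\geq\mA'(\IK)(\IK_g-\IK)=\mB'(K)(s_2-K)+\frac{\mA'(\IK)}K\,(\IK_{g\circ h}-1). \]
It therefore suffices to prove that $u\in W_0^{1,2}(\ID)$ and
\begin{equation}\label{tree}
\int_\ID|du|^2\leq\int_\ID|\chi^*\omega|^2-\int_\ID|\omega|^2.
\end{equation}

Near a point where $u>0$ we have $u=\rho_o+\rho_o\circ\chi$, where $o$ is the midpoint of the corresponding geodesic of $T$. Another admissible choice of $o$ changes $\rho_o$ locally by a constant. So $\omega_1=d\rho_o$ is well defined on $\{u>0\}$, and there
\[ {\rm div}\,\omega_1\geq0,\qquad |\omega_1|=|\omega|,\qquad |du-\omega_1|=|\chi^*\omega|. \]
The chain rule used here is valid since $\chi\in W^{1,2}_{loc}$ has finite distortion. In particular $u\in W^{1,2}(\ID)$. On $\{u=0\}$ we have $\rho_o\circ\chi=\rho_o$ for any fixed $o$, so $|\chi^*\omega|=|\omega|$ almost everywhere on that set.

For almost every $\xi\in\partial\ID$, the paths $t\mapsto t\xi$ and $t\mapsto\chi(t\xi)$, $\frac12<t<1$, have finite $|\omega|$-length, and so are Cauchy in $T$. Both tend to $\xi$. Since $\Phi\in L^1$, the length-area argument gives circular cross-cuts shrinking to $\xi$ whose $|\Phi|^{1/2}$-lengths tend to $0$. Both paths meet them. So $u(t\xi)\to0$, and $u\in W_0^{1,2}(\ID)$.

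It follows that $u$ is a $W^{1,2}$-limit of nonnegative functions with compact support in $\{u>0\}$. Hence $\int\langle\omega_1,du\rangle\leq0$. Expanding $|du-\omega_1|^2$ gives (\ref{tree}). \hfill$\Box$

\section{Bounds for the differentials}
Condition (\ref{L}) is used only in the next lemma.

\begin{lemma}\label{domar}
The functions $\mA_n'(\IK(z,f_n))$ are locally uniformly bounded in $X$.
\end{lemma}
\noindent{\bf Proof.} Apply Lemma \ref{theta} to $h_n$, and put $U=\log|\Theta|$ and $V=\re\mS\varepsilon$. As $\mS$ is an isometry of $L^2$, we have $\int V^2\leq|X|$. Also $U\leq2\log^+\mA_n'(\IK)+|V|+C$.

Let $j$ be large, and suppose $U>e^{j-1}$ at some point. Then either $|V|\geq e^{j-1}/2$, or $\log\mA_n'(\IK)\geq e^{j-3}$. In the second case (\ref{trunc}) gives $\min\{\IK,n\}\geq t_{j-3}$, and so $\mA_n(\IK)\geq A_{j-3}/2$. Hence
\begin{equation}\label{gamma}
\mA_n(\IK)+V^2\geq\gamma_j:=\tfrac14\min\{A_{j-3},e^{2j-2}\}\quad\mbox{on }\{U>e^{j-1}\},
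\end{equation}
and $\sum1/\gamma_j<\infty$ by (\ref{Lsum}).

Let $z\in X$ have distance at least $4r$ from $\partial X$, and suppose $e^k\leq U(z)<e^{k+1}$ with $k$ large. Put $z_k=z$. Given $z_j$ with $U(z_j)\geq e^j$, let $r_j\leq r$ be maximal such that $U\leq e^{j+1}$ on $\ID(z_j,r_j)$. If $r_j<r$, choose $z_{j+1}$ on the boundary of this disk with $U(z_{j+1})=e^{j+1}$.

By the sub-mean value inequality, the set $E_j=\ID(z_j,r_j)\cap\{U>e^{j-1}\}$ has area at least $(e^{-1}-e^{-2})\pi r_j^2$. No point lies in more than two of these sets. So (\ref{gamma}) and (\ref{energy}) give $\sum\gamma_jr_j^2\leq C$, for as long as the construction continues inside $X$. Thus
\[ \sum r_j\leq C\Big(\sum_{j\geq k}1/\gamma_j\Big)^{1/2}. \]
If $k$ exceeds a bound independent of $n$, the right side is less than $r$. Then the construction never stops, and $U$ is unbounded on $\ID(z,r)$. This is impossible, so $U$ is locally bounded above, uniformly in $n$.

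Consequently $\Lambda\leq C+|V|/2$ locally. So $\Lambda$, and also $(\nu-\nu(2))^+=\Lambda+\log^+(K/2)$, are bounded in $L^2_{loc}(X)$. Lemma \ref{cacc} with $\gamma=(\nu-\nu(2))^+$ now bounds $\Lambda$ in $W^{1,2}_{loc}(X)$. About each point there is therefore a circle, of radius bounded below, on which $\Lambda\leq C$. By the maximum principle the same holds inside. Since $\log\mA_n'(\IK)\leq2\Lambda+C$, the lemma follows. \hfill$\Box$

\medskip

This says nothing yet about $\Phi_n$ near a possible hair. We transfer the bound by means of the barrier.

\begin{lemma}\label{normal}
The functions $\Phi_n$ are locally uniformly bounded in $\ID$.
\end{lemma}
\noindent{\bf Proof.} Fix $z_*\in X$ and put $\rho_n=d_{\Phi_n}(\cdot,f_n(z_*))$. Then $|\nabla(\rho_n\circ f_n)|^2=a^{-2}\leq\mA_n'(\IK)/4$. So $\rho_n\circ f_n$ is locally uniformly bounded in $X$, by Lemma \ref{domar}. Let $u_n$ be the function of Lemma \ref{RS} for $g=f_0$. It is bounded in $L^2(\ID)$ by the Poincar\'e inequality, and
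\[ 0\leq\rho_n\leq u_n+\rho_n\circ f_n\circ h_0. \]
So the subharmonic functions $\rho_n$ are bounded in $L^2_{loc}(\ID)$. The Caccioppoli inequality then bounds $|\nabla\rho_n|^2=|\Phi_n|$ in $L^1_{loc}(\ID)$. \hfill$\Box$

\section{The hairs}
By (\ref{energy}) and the Courant-Lebesgue lemma, the homeomorphisms $h_n$ are equicontinuous on $\oD$. Passing to a subsequence, $h_n\to h$ uniformly and weakly in $W^{1,2}$, and $\Phi_n\to\Phi$ locally uniformly. We have $\Phi\not\equiv0$. Otherwise $|(h_n)_\wbar|^2\leq|\Phi_n|/c_0\to0$, and $h$ would be conformal. Near a point with $\Phi\neq0$, natural coordinates for $\Phi_n$ converge smoothly to one for $\Phi$. We always write $h_n$ in the former.

As a uniform limit of homeomorphisms, $h:\oD\to\overline X$ is a monotone surjection. So $\Omega=h^{-1}(X)$ is a domain in $\ID$. The set of hairs is $Z=\ID\setminus\Omega$. Since $|\partial_yh_n|^2=b^2\leq ab$ and $|h_n(Z)|\to0$,
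\begin{equation}\label{Z}
h_y=0\ \mbox{ almost everywhere on }Z,\qquad \int_\Omega J(w,h)\,dw=|X|.
\end{equation}

On matrices with $\det\xi\geq0$, the $W_n$ increase to a limit $W$. It equals $\mA(\IK(\xi))\det\xi$ if $\det\xi>0$, and $\frac12\mA'(\infty)|\xi|^2$ if $\det\xi=0$, with $W(0)=0$. The weak lower semicontinuity of each $\int W_m$ and the minimality of $h_n$ give
\begin{equation}\label{min}
\int_\ID W(Dh)\leq\liminf_{n\to\infty}\mE_n(f_n)\leq\limsup_{n\to\infty}\mE_n(f_n)\leq\int_\ID W(D\tilde h)
\end{equation}
for every $\tilde h\in h_0+W_0^{1,2}(\ID)$ with nonnegative Jacobian.

\subsection{Regularity away from the hairs.}
\begin{lemma}\label{Kbound}
The distortions $K_n=K(w,h_n)$ are locally uniformly bounded in $\Omega$.
\end{lemma}
\noindent{\bf Proof.} If $\mA'$ is unbounded, this follows from Lemma \ref{domar} and (\ref{trunc}). So let $\mA'$ be bounded. Let $R$ be a closed natural square in $\Omega\setminus\Phi^{-1}(0)$. We prove one estimate in each coordinate direction.

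First apply Lemma \ref{cacc} with $\gamma=(e^\nu-e^{\nu(2)})^+$. Here $\gamma^2/\gamma'\leq e^\nu\leq CK_n$, and $e^\nu|\partial_1\nu|^2dz=a^{-1}\nu_x^2\,dx\,dy$. As $a\leq C$ for $K_n>2$, and $d\log K\leq d\nu$, we obtain from (\ref{energy})
\begin{equation}\label{hor}
\int_R|\partial_x\log^+(K_n/2)|^2\,dx\,dy\leq C.
\end{equation}

Next put $Q_n(K)=\int_2^Kt\,d\lambda(t)$, with $\lambda$ defined by $\mA_n$, and let $Q=Q_n(K_n)$. By (\ref{compat}), $\theta_x=Q_y$ and $\theta_y=-Q_x/c$. So $(Q_x/c)_x+Q_{yy}=0$. Test this against $\phi^2\gamma(Q)$ with $\gamma$ strictly monotone. Since $c\geq1$, we get
\begin{equation}\label{test}
\int\phi^2|\gamma'|\,Q_y^2\leq4\int\frac{\gamma^2}{|\gamma'|}\,|\nabla\phi|^2.
\end{equation}
Now $2\,d\lambda=d\log\mA_n'(\IK)+d\log(1-K^{-2})$. The functions $\mA_n'$ lie between fixed positive constants, and the measure $d\mA_n'$ is obtained from $d\mA'|_{(1,n]}$ by moving mass at most $1$ to the right. There are two cases.
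\begin{itemize}
\item If $\int t\,d\mA'(t)<\infty$, then $Q_n(\infty)-Q_n(K)$ is at least $1/K$, and tends to $0$ as $K\to\infty$ uniformly in $n$. Take $\gamma=1/(Q_n(\infty)-Q)$ and $F_n=-\log(Q_n(\infty)-Q_n)$.
\item If $\int t\,d\mA'(t)=\infty$, then $Q_n(K)\to\infty$ as $n,K\to\infty$. Take $\gamma=1/(1+Q)$ for $Q\geq0$ and $\gamma=1-Q$ for $Q<0$, and put $F_n=\log(1+Q_n^+)$. Where $Q<0$ we have $|Q|\leq2\log(a/a(2))$. So $\gamma^2/|\gamma'|\leq C(1+a^2)$, which is bounded in $L^1_{loc}$ by (\ref{energy}).
\end{itemize}
In both cases $F_n$ is nondecreasing, $\sup_nF_n(M)<\infty$ for each $M$, and $F_n(K)\to\infty$ as $n,K\to\infty$. By (\ref{test}),
\begin{equation}\label{ver}
\int_R|\partial_yF_n(K_n)|^2\,dx\,dy\leq C.
\end{equation}

Suppose that, along a subsequence, $K_n(p_n)\to\infty$ with $p_n$ in the concentric square of half the size. By the maximum principle there is a path from $p_n$ to $\partial R$ on which $K_n\geq K_n(p_n)-1$. It meets either all horizontal or all vertical lines in a band of definite width.

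In the first case, (\ref{hor}) provides a horizontal line across $R$ on which $K_n\to\infty$ uniformly. Every vertical line meets this one, so (\ref{ver}) shows that $K_n\to\infty$ in measure on $R$. In the second case we use the two estimates in the other order, with the same conclusion.

For this subsequence, the set of points near which $K_n\to\infty$ in measure is therefore nonempty, open and closed in $\Omega\setminus\Phi^{-1}(0)$. Since $b\leq C/K_n$ for $K_n\geq2$, we get $h_y=0$ almost everywhere in $\Omega$. This contradicts (\ref{Z}). So $K_n$ is locally bounded off the zeros of $\Phi$, and near the zeros too by the maximum principle. \hfill$\Box$

\medskip

By (\ref{Z}) the map $h|_\Omega$ is not constant. So it is a locally quasiconformal homeomorphism onto $X$. Let $f:X\to\Omega$ be its inverse. Lemma \ref{qr} and the Schauder estimates show that $f_n\to f$ in $C^1_{loc}(X)$, and that $f$ is a diffeomorphism with locally H\"older continuous derivatives. Passing to the limit in (\ref{frame}),
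\begin{equation}\label{limframe}
h_x=ae^{i\theta},\quad h_y=ibe^{i\theta},\quad a>b>0\qquad\mbox{in }\Omega\setminus\Phi^{-1}(0).
\end{equation}

\subsection{Hairs have no free ends.}
Let $\ell$ be a real affine function which is positive on $X$. Put $v_n=\ell\circ h_n>0$, $v=\ell\circ h$, and $N=\{w\in\ID:v(w)=0\}\subset Z$.

\begin{lemma}\label{tips}
If a vertical arc free of zeros of $\Phi$ meets $N$, then it lies in $N$. If a zero of $\Phi$ lies in $N$, then so do at least two of the vertical prongs issuing from it.
\end{lemma}
\noindent{\bf Proof.} Work in a natural square, and suppose $v(0,y_1)>0$. There are $\epsilon,d>0$ such that $v_n(x,y_1)\geq\epsilon$ for $|x|\leq d$ and large $n$. Let $y_2<y_1$, put $k=\pi/(2d)$, and set
\[ \psi=\epsilon\big(e^{k(y-y_1)}\cos kx-e^{k(y_2-y_1)}\big). \]
On the rectangle $|x|\leq d$, $y_2\leq y\leq y_1$ we have $\psi_{xx}+c\,\psi_{yy}\geq0$, because $c\geq1$. Also $\psi\leq v_n$ on its boundary. By (\ref{nondiv}), $\psi\leq v_n$ throughout. So $v(0,y)>0$ for $y_2<y\leq y_1$. The same argument works upwards, and the first claim follows.

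Let $w_*\in N$ be a zero of $\Phi$ with at most one prong in $N$. Vertical arcs which pass closer and closer to $w_*$, and are not prongs, accumulate on two adjacent prongs. So by the first claim, near $w_*$ the set $N$ consists of $w_*$ and at most one prong. Choose a small neighbourhood $D=\{|\zeta|<\epsilon_0\}$ of $w_*$. Then $\partial D$ meets $N$ in at most one point. If it missed $N$, the minimum principle for $v_n$ would give $v(w_*)>0$. So $\partial D\cap N=\{q\}$, with $q$ on the prong.

Put $Y_n=d_{-\Phi_n}(\cdot,q)$. Off the zeros of $\Phi_n$ it has locally the form ${\rm const}+|y-y_0|$, a maximum of two solutions of the scalar equation (\ref{nondiv}). At a zero of $\Phi_n$ we have $\nabla Y_n=0\neq\nabla v_n$. The strong maximum principle therefore shows that $v_n-\epsilon Y_n$ attains its minimum over $\overline D$ on $\partial D$, for every $\epsilon>0$.

Fix $q'\in N\cap D$ close to $q$. By (T2), $Y_n(q')\to2\eta$ for some $\eta>0$. On $\partial D$ we have $Y_n\leq C|w-q|$, and $v>0$ except at $q$. So there is $\epsilon>0$ with $v_n\geq\epsilon(Y_n-\eta)$ on $\partial D$ for all large $n$. The same then holds in $D$. This gives $v(q')\geq\epsilon\eta$, a contradiction. \hfill$\Box$

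\subsection{There are no hairs.}
Since $\Phi$ need not be integrable, a vertical path may have both ends at one boundary point. We exclude a collapsed path of this kind by a one-sided variation.

\begin{lemma}\label{nohair}
$Z=\emptyset$.
\end{lemma}
\noindent{\bf Proof.} Suppose $w\in Z$. By the convexity of $X$ we may choose $\ell$ to vanish at $h(w)$, so that $N\neq\emptyset$. By Lemma \ref{tips} and (T1), $N$ contains a vertical path $L$ which divides $\ID$ in two. As $\Omega$ is connected, one side of $L$ lies in $Z$. By (\ref{Z}), $h$ is constant on the vertical arcs on that side. So $h$ takes a constant value $z_0\in\partial X$ on $L$.

Since $h$ is injective on $\partial\ID$, both ends of $L$ converge to $f_0(z_0)$. Thus $L$ closes up to a Jordan curve. The maximum principle for $h_n$ shows that $h=z_0$ inside it.

So $h^{-1}(z_0)$ has nonempty interior. The boundary of this interior separates $\ID$, and hence contains a point at which $\Phi\neq0$. Take a natural square about that point. By Lemma \ref{tips} and (\ref{Z}), $h=z_0$ on a vertical strip $x_0\leq x\leq x_1$ of the square. But $h$ is not constant on the square. Replacing $\zeta$ by $-\zeta$ if necessary, we find $x_2>x_1$ and a smooth compactly supported $\phi(y)$ such that $\phi\,Dh\neq0$ on a subset of $\{x_1<x<x_2\}$ of positive measure.

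Let $\psi(x)$ be continuous, zero outside $[x_0,x_2]$, linear on $[x_0,x_1]$, and equal to $x-x_2$ on $[x_1,x_2]$. For small $\epsilon>0$ put
\[ \tau(x,y)=\big(x+\epsilon\phi(y)^2\psi(x),\,y\big),\qquad \tilde h=h\circ\tau^{-1}. \]
The energy is conformally invariant, so we compute it in the coordinate $\zeta$ and pull back by $\tau$. The strip $x_0<x<x_1$ contributes nothing. For $x_1<x<x_2$ the first row of $D\tau$ is $(\alpha,\beta)$, where $\alpha=1+\epsilon\phi^2$ and $\beta^2\leq C\epsilon^2\phi^2$. Thus
\[ (1+\beta^2)/\alpha\leq1-\epsilon\phi^2+C\epsilon^2\phi^2. \]
On $Z$ the energy density is multiplied by $(1+\beta^2)/\alpha$, by (\ref{Z}). On $\Omega$, by (\ref{limframe}), the density $\mA(\IK)J$ becomes $\mA(\tilde\IK)J$, where $2\tilde\IK=K(1+\beta^2)/\alpha+\alpha/K$. Hence
\[ 2(\tilde\IK-\IK)\leq-\epsilon\phi^2(K-1/K)+C\epsilon^2\phi^2K. \]
For small $\epsilon$ the right side is nonpositive where $K\geq2$, and at most $C\epsilon^2$ elsewhere.

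So the change in density, divided by $\epsilon$, is bounded above by $C\epsilon J$. Its upper limit as $\epsilon\to0$ is negative wherever $\phi\,Dh\neq0$. By Fatou's lemma, $\int W(D\tilde h)<\int W(Dh)$ for small $\epsilon$. This contradicts (\ref{min}). \hfill$\Box$

\section{Diffeomorphism and uniqueness; proof of Theorem \ref{thm1}}
By Lemma \ref{nohair}, $f$ is a diffeomorphism of $X$ onto $\ID$. The map $h:\oD\to\overline X$ is a continuous bijection, so $f\in\mF(f_0)$. Taking $\tilde h=g^{-1}$ in (\ref{min}) shows that $\mE(f)\leq\mE(g)$ for all $g\in\mF(f_0)$. Taking $\tilde h=h$ shows that $\mE_n(f_n)\to\mE(f)$.

Let $g$ be any minimiser. Then $\mE_n(g)-\mE_n(f_n)\leq\mE(f)-\mE_n(f_n)\to0$. Since $f_n\to f$ in $C^1_{loc}$, Lemma \ref{RS} and Fatou's lemma give $\IK(w,g\circ h)=1$ almost everywhere. As $g\circ h\in W^{1,1}_{loc}(\ID)$, this map is holomorphic. It is the identity on $\partial\ID$, so $g=f$.

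Finally let $\mA$ be smooth. Then $\mA_n'\to\mA'$ locally uniformly, so $h$ satisfies (\ref{AH}) with the holomorphic function $\Phi$. This equation determines $\mu_h$ as a smooth function of $\Phi/|h_w|^2$, and so takes the form $h_\wbar={\cal H}(w,h_w)$. Along our solution $h_w\neq0$, so ${\cal H}$ is smooth there. By (\ref{c}), its derivative in the second variable has norm at most $|\mu_h|<1$. The Schauder estimates now give $h\in C^\infty$. \hfill$\Box$

\section{Unbounded distortion; proof of Theorem \ref{thm2}}
We now assume $\sum1/A_j=\infty$, and normalise so that $0\in X\subset\ID$. The barrier will be conformal outside a sequence of thin channels. Each channel carries a function which forces every competitor to have large distortion near the inner end of the channel. We build this function by pushing a charge along the channel, in the manner of Runge's theorem.

\begin{lemma}\label{moments}
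There is $C_0\geq2$ with the following property. For each bounded real $\rho$ supported in $[0,2]$ and each $m\geq1$, there is a real Lipschitz function $\tilde\rho$ supported in $[1,2]$, with the same moments of order less than $m$, such that $\Lip\tilde\rho\leq C_0^m\|\rho\|_\infty$.
\end{lemma}
\noindent{\bf Proof.} Take $\tilde\rho=(t-1)(2-t)P(t)$ on $[1,2]$, where the polynomial $P$ of degree less than $m$ is determined by the moments. Then
\[ \|P\|^2:=\int_1^2(t-1)(2-t)P^2\,dt=\int\rho P\,dt\leq2\|\rho\|_\infty\max_{[0,2]}|P|. \]
Expanding in orthogonal polynomials gives $\|P\|_{C^1[0,2]}\leq C^m\|P\|$, and the lemma follows. \hfill$\Box$

\begin{lemma}\label{channel}
Let $0<\epsilon<1$ and $M>1$. There are a finite union of disks $\mC\subset\{|\im z|<\epsilon\}$, a step function $\kappa\geq M$ on $\mC$, a disk $\Delta\subset\mC\cap\ID(0,\epsilon)$, and real Lipschitz functions $u$, $U$ with $U$ harmonic in $\ID(0,3)$, such that
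\begin{enumerate}
\item[(i)] $\int_\mC\mB(\kappa)\leq C\epsilon$, with $C$ an absolute constant;
\item[(ii)] $|\nabla u|\leq2$ and $|\nabla U|\leq2$ outside $\mC$;
\item[(iii)] $|\nabla u|^2\leq\mB'(\kappa)$ and $|\nabla U-\kappa\nabla u|^2\leq4\kappa\mB(\kappa)$ in $\mC$;
\item[(iv)] $\int_\Delta|\nabla u|^2\geq M$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} {\em The channel.} Let $q$ be an absolute integer constant, fixed below. Let $I$ be the set of multiples $j$ of $q$ with $A_j\leq j^2$. As $A_j$ is nondecreasing, $\sum_{j\in I}1/A_j=\infty$. Let $j_1<j_2<\cdots$ be the elements of $I$ beyond a threshold, which we take large in terms of $\epsilon$, $M$ and $\mA$. Define $\kappa_i>1$ by $\frac12(\kappa_i+1/\kappa_i)=t_{j_i}$, and put $r_i=\epsilon/A_{j_i}$. Then
\begin{equation}\label{levels}
\mB(\kappa_i)=A_{j_i},\quad M\leq\kappa_i\leq Cj_i^2,\quad \mB'(\kappa_i)\geq\tfrac14\exp(e^{j_i}),\quad r_i\geq j_i^{-3}.
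\end{equation}
Put $x_1=0$ and $x_{i+1}=x_i+r_i$, and let $n_*$ be the first index with $x_{n_*}>3$. With $R=4C_0$, $r_0=4Rr_1$ and $\kappa_0=\kappa_1$, set
\[ D_0=\ID(0,5r_0),\qquad D_i=\ID(x_i,Rr_i)\quad(1\leq i<n_*),\qquad \Delta=\ID(-r_0,r_0/2). \]
We may assume $5r_0<\epsilon$. Let $\mC=\bigcup D_i$, and let $\kappa(z)=\kappa_i$, where $i$ is the largest index with $z\in D_i$. Since $\sum_{1\leq i<n_*}A_{j_i}r_i^2=\epsilon x_{n_*}\leq4\epsilon$, we have (i). The disk $\Delta$ lies in $D_0$ and meets no other $D_i$.

{\em The charges.} We construct real Lipschitz functions $\rho_i$ supported in $[x_i,x_i+r_0]$ for $1\leq i\leq n_*$. With $\rho_0=0$, we write
\[ G_i(z)=\int\frac{\rho_{i+1}(t)-\rho_i(t)}{z-t}\,dt,\qquad M_i=2+\Lip\rho_i. \]
We shall arrange that, for $0\leq i<n_*$,
\begin{equation}\label{G}
|G_i|\leq2^{-i}\ \mbox{ outside }D_i,\qquad |G_i|\leq2^{-i-3}\,\mB'(\kappa_i)^{1/2}\ \mbox{ everywhere}.
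\end{equation}

To begin, let $m=j_1$, and let $P(s)$ be the multiple of $s^{m+1}(1-s)^{m+1}$ with $\int_0^1P=4^{m+1}$. Put $\rho_1(t)=(-1)^mP^{(m)}(t/r_0)/m!$ on $[0,r_0]$. Integration by parts gives
\[ G_0(z)=\int_0^1\frac{P(s)\,ds}{(z/r_0-s)^{m+1}}. \]
So $|G_0|\leq1$ outside $D_0$, and $|G_0(-r_0)|\geq2^{m+1}$. Cauchy's estimates give $M_1+\|G_0\|_\infty\leq C^{j_1}/r_0$, and (\ref{G}) holds for $i=0$.

Given $\rho_i$, let $\eta$ be the piecewise linear cut-off which is $1$ for $t\leq x_i+r_i$ and $0$ for $t\geq x_i+2r_i$. Put $m=\lceil i+\log_2M_i\rceil$. Lemma \ref{moments}, rescaled, gives $\tilde\rho$ supported in $[x_i+r_i,x_i+2r_i]$ with the same first $m$ moments as $\eta\rho_i$. Set $\rho_{i+1}=(1-\eta)\rho_i+\tilde\rho$.

The difference $\rho_{i+1}-\rho_i$ is supported in $[x_i,x_i+2r_i]$, is bounded by $2C_0^mM_i$, and has $m$ vanishing moments. Outside $D_i$ this gives
\[ |G_i|\leq2C_0^mM_i\Big(\frac2R\Big)^m\frac2{R-2}\leq2^{-m}M_i\leq2^{-i}. \]
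The Cauchy transform of a Lipschitz function supported in an interval of length at most $1$ is bounded by an absolute multiple of its Lipschitz constant. Hence
\[ M_{i+1}+\|G_i\|_\infty\leq(2^iM_i/r_i)^{C_1} \]
for an absolute constant $C_1$. Fix $q$ with $e^q\geq2C_1$. If $\log M_i\leq e^{j_i}/(10C_1)$, as is true for $i=1$, then
\[ \log(M_{i+1}+\|G_i\|_\infty)\leq e^{j_i}/5\leq e^{j_{i+1}}/(10C_1). \]
So the induction continues, and (\ref{G}) follows from (\ref{levels}).

{\em The functions.} Let $U_i=\int(\rho_{i+1}-\rho_i)(t)\log|z-t|\,dt$, so that $|\nabla U_i|=|G_i|$. Put
\[ U=\sum_{0\leq i<n_*}U_i,\qquad u=\sum_{0\leq i<n_*}U_i/\kappa_i. \]
Then $U$ is the potential of $\rho_{n_*}$, and so is harmonic in $\ID(0,3)$. Property (ii) and the first half of (iii) follow from (\ref{G}).

Next, $\nabla U-\kappa\nabla u=\sum_l(1-\kappa/\kappa_l)\nabla U_l$. Consider a point at which $i$ is the largest index with $z\in D_i$. The terms with $l>i$ are at most $2^{-l}$. For $l\leq i$, convexity gives $(\kappa-\kappa_l)\mB'(\kappa_l)\leq\mB(\kappa)$, so the term is at most
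\[ 2^{-l-3}(\kappa-\kappa_l)\,\mB'(\kappa_l)^{1/2}\leq2^{-l-3}\big(\kappa\mB(\kappa)\big)^{1/2}. \]
This completes (iii).

On $\Delta$ we have $|\nabla u|\geq|G_0|/\kappa_1-1$, and $\int_\Delta|G_0|^2\geq4^{j_1+1}|\Delta|$ by the sub-mean value inequality. So by (\ref{levels}), $\int_\Delta|\nabla u|^2\geq C^{-1}4^{j_1}j_1^{-10}-1$. This proves (iv). \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{thm2}.} For $n\geq2$ apply Lemma \ref{channel} with $\epsilon=2^{-n-2}$ and $M=n$, and translate the result by $2^{-n}i$. This gives disjoint channels $\mC_n$, which we intersect with $X$, and disks $\Delta_n$ converging to $0$. Let $V_n$ be the harmonic conjugate of $U_n$.

On $\mC_n$, define a Beltrami coefficient $\mu$ by requiring that the linear distortion be $\kappa$ and the direction of greatest stretch be that of $\nabla V_n$ (any direction, where this vanishes). Put $\mu=0$ elsewhere. By (i), $\mB(K_\mu)$ is integrable over $\ID(0,2)$.

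By (\ref{levels}) we have $\mB(\kappa_i+1)\geq\frac14\exp(e^{j_i})$ with $\kappa_i\leq Cj_i^2$, for arbitrarily large $j_i$. Hence $\int^\infty t^{-2}\log\mB(t)\,dt=\infty$. Ryazanov, Srebro and Yakubov \cite{RSY} prove that, for a nondecreasing convex $\mB$ with this divergence property, the Beltrami equation has a homeomorphic $W^{1,1}_{loc}$ solution whenever $\mB(K_\mu)$ is integrable. Take such a solution on $\ID(0,2)$. It maps $X$ onto a Jordan domain. Composing with a Riemann map gives a barrier $f_0$ with coefficient $\mu$.

Let $g\in\mF(f_0)$ and $H=g^{-1}$. Fix $n$ and drop the subscript. The functions $u\circ H$ and $u\circ h_0$ have the same boundary values, and the Jacobian is a null Lagrangian. So
\begin{align*}
2\int_X\nabla u\cdot\nabla U=2\int_Xdu\wedge dV&=2\int_\ID d(u\circ H)\wedge d(V\circ h_0)\\
&\leq\int_\ID|\nabla(u\circ H)|^2+\int_\ID|\nabla(V\circ h_0)|^2\\
&\leq\int_XK_g|\nabla u|^2+\int_\mC\frac{|\nabla U|^2}\kappa+\int_{X\setminus\mC}K_{f_0}|\nabla U|^2.
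\end{align*}
The last step uses the choice of $\mu$ on $\mC$. By (ii), all the integrals over $X\setminus\mC$ are at most $C(\mE(f_0)+\mE(g))$. Completing the square on $\mC$ and using (i) and (iii), we get
\[ \int_\mC(\kappa-K_g)|\nabla u|^2\leq\int_\mC\frac{|\nabla U-\kappa\nabla u|^2}\kappa+C\big(\mE(f_0)+\mE(g)\big)\leq C_g, \]
with $C_g$ independent of $n$. By (iii) and convexity,
\[ (K_g-\kappa)^+|\nabla u|^2\leq(K_g-\kappa)^+\mB'(\kappa)\leq\mB(K_g). \]
Therefore, for all large $n$,
\[ \int_{\Delta_n}(\kappa-K_g)^+|\nabla u_n|^2\leq C_g+\mE(g). \]
If $K_g\leq M_0$ almost everywhere near $0$, then by (iv) the left side is at least $n(n-M_0)$ for large $n$. This is impossible. \hfill$\Box$

\end{document}
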